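\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Rad}{Rad}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\kb}{\overline k}
\newcommand{\Fb}{\overline F}

\begin{document}

\centerline{\Large\bf RESOLUTION OF SINGULARITIES}
\medskip
\centerline{\Large\bf UP TO PURELY INSEPARABLE LOCAL COVERS}

\vskip 1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract}\footnote{{\it Key words and phrases:} Resolution of singularities, perfect closure, inseparable local uniformization, wild quotient singularities, local cohomology.\hfill\break {\it 2020 Subject Classification:} 14E15, 14G17, 13A35, 13D45.}.
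Let $X$ be a variety of any dimension over a field of characteristic $p>0$. T.~Kawasaki proved that $X$ has a Cohen-Macaulay birational model. M.~Temkin proved that every valuation of $k(X)$ can be uniformized after a purely inseparable extension, on a model which depends on the valuation. We construct a single projective birational morphism $X'\to X$ such that $X'$ is covered by open sets which have regular, finite, purely inseparable covers. A given closed subset of $X$ becomes a simple normal crossings divisor on these covers. Thus the perfect closure of every variety has a resolution of singularities. In particular, in every local ring of $X'$ the lower local cohomology modules are killed by a power of Frobenius, and tight closure coincides with Frobenius closure.

\section{Introduction}

In this paper $k$ is a field of characteristic $p>0$, and a variety is an integral separated $k$-scheme of finite type.

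L. T. Nhan and P. H. Quy \cite{NQ} showed that the attached primes of local cohomology modules behave well under localization and completion exactly over the universally catenary local rings with Cohen-Macaulay formal fibers. Their proof uses systems of parameters chosen in annihilators of local cohomology. By blowing up parameters of this kind, T. Kawasaki \cite{Kaw} had constructed Cohen-Macaulay birational models; see \cite{Ces} and \cite{MB} for later developments. This line of work goes back to G. Faltings \cite{Fa}, and its goal is resolution of singularities. Resolution is known in characteristic zero \cite{Hi} and in dimension at most three \cite{CP}. There are recent announcements on the general problem, such as \cite{Hu} and \cite{Ti}, which are not used here.

In arbitrary dimension, regular models are obtained by extending the function field. A. J. de Jong \cite{dJ1} proved that a finite extension suffices, and M. Temkin \cite{Te2} showed that its degree can be taken to be a power of $p$. D. Abramovich and F. Oort \cite{AO} asked whether the extension can be purely inseparable. Such an extension changes neither the topology nor the \'etale site. Temkin's inseparable local uniformization theorem \cite{Te1} gives a positive answer along any one valuation of $k(X)$. The models that it provides for different valuations are unrelated, so one meets the inseparable form of Zariski's patching problem: is there one proper birational model which works for all valuations? Our main result gives such a model.

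\begin{theorem}\label{T:1}
Let $X$ be a variety over $k$ and $Z\subsetneq X$ a closed subset. There are a projective birational morphism $X'\to X$ with $X'$ normal, and a finite open covering $X'=\bigcup_a V_a$, with the following property. For each $a$ there is a finite, surjective, purely inseparable morphism of varieties $\widetilde V_a\to V_a$ such that
\begin{enumerate}[\rm (i)]
\item $\widetilde V_a$ is regular;
\item the reduced preimage of $Z$ in $\widetilde V_a$ is a simple normal crossings divisor.
\end{enumerate}
\end{theorem}

The schemes $V_a$ and $\widetilde V_a$ have the same perfect closure. So, for $k$ perfect, the perfect closure of $X'$ is perfectly smooth in the sense of \cite[Appendix A]{Zhu}. In other words, resolution of singularities holds for perfect closures of varieties. Since every valuation centered on $X$ has a center on $X'$, the theorem also implies inseparable local uniformization. It has the following consequence for local rings.

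\begin{corollary}\label{C:1}
Let $R$ be a local domain essentially of finite type over $k$. There is a nonzero ideal $I$ of $R$ such that every local ring $(B,\m)$ of $\Proj R[It]$ has the following properties.
\begin{enumerate}[\rm (i)]
\item $B$ has a module-finite, purely inseparable extension which is regular. In particular, $B$ has a finitely generated maximal Cohen-Macaulay module.
\item $H^i_{\m}(B)$ is killed by a power of Frobenius for all $i<\dim B$.
\item The tight closure of every ideal of $B$ equals its Frobenius closure.
\end{enumerate}
\end{corollary}

In Theorem \ref{T:1} the function field of $\widetilde V_a$ may depend on $a$. The question of Abramovich and Oort asks for one field extension, and it is not settled here. We also do not claim that $X'\to X$ is an isomorphism over the regular locus.

The proof starts from de Jong's equivariant towers of stable curves \cite{dJ1,dJ2}. These present $X$, up to modification and Frobenius, as the quotient of a toroidal variety by a finite group. In characteristic zero such quotients were resolved by Abramovich and de Jong \cite{AdJ}. In characteristic $p$ the difficulty is wild ramification. We arrange that all fixed loci are unions of strata, and then take $p$-power roots of very different orders at the different levels of the tower. After a toroidal modification, and with a suitable choice of roots near each point, every wild element of the stabilizer moves one coordinate much more than the others. We prove that this forces the quotient to be toroidal.

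Several ingredients have known origins. Temkin \cite{Te1} used inseparable extensions of the base of a curve fibration to remove wild ramification. Our invariant coordinates come from normalized traces, in the manner of Tate \cite{Ta}. The quotient by one element of order $p$ is a logarithmic variant of a theorem of Kir\'aly and L\"utkebohmert \cite{KL}.

Section 2 collects the facts on toroidal varieties and stable curves that we need. Theorem \ref{T:1} and Corollary \ref{C:1} are proved in Section 3.

\section{Preliminaries}

We assume that $k$ is perfect until the last paragraph of the proof of Theorem \ref{T:1a}. A {\it point} of a variety $Y$ means a $\kb$-point. Its {\it local ring} means the Henselization of the local ring of $Y_{\kb}$. If a finite group $G$ acts on a projective variety $Y$, then $G_y$ is the stabilizer of a point $y$. If $A$ is the local ring of $y$, then $A^{G_y}$ is the local ring of its image in $Y/G$.

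Let $A$ be the local ring of a point on a normal variety of dimension $d$, and let $x_1,\ldots,x_d\in\Frac(A)^\times$. Put $P=\{m\in\Z^d\mid x^m\in A\}$. We call $x_1,\ldots,x_d$ {\it toric coordinates} of $A$ if $P$ is a finitely generated monoid which generates $\Z^d$, and the map $\kb[P]\to A$ identifies $\widehat A$ with the completion of $\kb[P]$ at a maximal ideal. In this situation we use the following terms.
\begin{itemize}
\item A {\it monomial} is an element $\varepsilon x^m$ with $\varepsilon\in A^\times$ and $m\in\Z^d$.
\item The {\it strata} and the {\it boundary} of $\Spec A$ are the preimages of the torus orbits and of the toric boundary. The {\it cone} of the point is the real cone dual to $P$.
\item The ideal $\n=\n_A$ is generated by the monomials in the maximal ideal of $A$. It defines the closed stratum.
\end{itemize}
A normal variety with a boundary divisor is {\it toroidal} if every point has toric coordinates which define this boundary. The complement of the boundary is the {\it interior}. Quotients and covers of toroidal varieties are given the image and the preimage of the boundary.

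\begin{lemma}\label{L:toric}
Let $x_1,\ldots,x_d$ be toric coordinates of $A$.
\begin{enumerate}[\rm (i)]
\item An element of $\Frac(A)$ which is invertible outside the boundary is a monomial. The fractional ideal of a Weil divisor supported on the boundary is generated by monomials.
\item For a face $F$ of $P$, the elements $x^m$ with $m\in P\setminus F$ generate a prime ideal $\p_F$, and $A/\p_F$ has toric coordinates with monoid $F$. The sets $V(\p_F)$ are the closures of the strata. Any intersection of the ideals $\p_F$ is generated by monomials.
\item A monomial which lies in the $A$-module generated by some monomials is divisible by one of them. If each of three monomials lies in the module generated by the other two, then they are totally ordered by divisibility.
\item Any elements $x'_j\in x_j(1+\n)$, $j=1,\ldots,d$, are toric coordinates of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
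Statements (i), (ii) and the first part of (iii) are standard, see \cite{KKMS} and \cite{Kat}. For the second part of (iii), choose one of the three monomials which is minimal for divisibility. It is divisible by a second one, so these two are associated, and they divide the third. In (iv), the new map $\kb[P]\to A$ sends each $m\in P$ to an associate of $x^m$, and agrees with the old map modulo $\n$. So it induces a surjection on completions. A surjection between domains of dimension $d$ is an isomorphism.
\end{proof}

\begin{lemma}\label{L:dominate}
Let $X$ be a projective variety and $Z\subsetneq X$ a closed subset. There is a finite set $\Phi\subseteq k(X)^\times$ with the following property. Let $Y$ be a toroidal variety with $k(X)\subseteq k(Y)$, such that all elements of $\Phi$ are invertible on the interior of $Y$. Then the rational map from $Y$ to $X$ is a morphism, and it sends the interior into $X\setminus Z$.
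\end{lemma}

\begin{proof}
Let $\xi_0,\ldots,\xi_r$ be the nonzero homogeneous coordinates on $X$. Let $s$ be a form of degree $e$ which vanishes on $Z$ but not on $X$. Let $\Phi$ consist of the nonzero functions among $\xi_a/\xi_b$, $1-\xi_a/\xi_b$ and $s/\xi_a^e$. For $f=\xi_a/\xi_b\ne1$, apply Lemma \ref{L:toric}(i),(iii) to $1,f,1-f$. It shows that at each point of $Y$ either $f$ or $1/f$ is regular. So locally one of the $\xi_a$ divides all the others, and the map is a morphism. The functions $s/\xi_a^e$ give the last assertion.
\end{proof}

A {\it toroidal modification} is a projective birational morphism $Y'\to Y$ which is given, in toric coordinates at each point of $Y$, by a subdivision of the cone. These coordinates are then toric coordinates at all points above the given one. A toroidal variety is {\it strict} if the components of its boundary are normal. In that case its cones form a conical polyhedral complex. The groups $M_y$ of monomials modulo units at the points $y$ give an integral structure on this complex.

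\begin{lemma}\label{L:subdiv}
\begin{enumerate}[\rm (i)]
\item {\rm (\cite{Ni}, \cite{IT}, \cite[7.2]{dJ1}).} Let a finite group $H$ act on a toroidal variety, preserving the boundary. There is an equivariant toroidal modification which is smooth, has simple normal crossings boundary, and on which distinct boundary components in the same $H$-orbit are disjoint.
\item {\rm (\cite[Chapter II]{KKMS}).} Every conical polyhedral complex with integral structure has a projective subdivision into regular cones. A projective rational subdivision of the complex of a strict toroidal variety defines a toroidal modification, which is again strict.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{L:stable}
\begin{enumerate}[\rm (i)]
\item {\rm (\cite[2.24, 4.17]{dJ1}).} Let $C$ be a smooth, projective, geometrically connected curve over a function field over $k$, with at least three distinct marked rational points. After a finite field extension, $C$ extends to a stable pointed curve over a projective model of the base field.
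\item {\rm (\cite{DM}, \cite{Kn}).} The scheme of isomorphisms between two stable pointed curves is finite and unramified over the base. In particular, over a normal variety an isomorphism of generic fibers extends uniquely.
\item {\rm (\cite[Proposition 10.3.48]{Liu}).} The quotient of a projective semistable curve over a discrete valuation ring, with smooth generic fiber, by a finite group of automorphisms over that ring is semistable. Its nodes are the images of the nodes whose branches are not exchanged by their stabilizers.
\end{enumerate}
\end{lemma}

\section{Main results}

The proof has three parts. We first give a condition under which a wild quotient is toroidal (Lemmas \ref{L:wild} and \ref{L:quot}). We then construct towers of curves whose fixed loci are unions of strata (Lemmas \ref{L:local} and \ref{L:tower}). Finally we show that the condition holds on such towers after taking suitable roots (Lemma \ref{L:twist}).

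Let $A$ have toric coordinates $x_1,\ldots,x_d$. Let $\Gamma$ be a finite group of $\kb$-automorphisms of $A$ such that
$$u_{\sigma,j}:=\sigma(x_j)/x_j\in A^\times\quad\text{for all }\sigma\in\Gamma\text{ and all }j.$$
Then $\Gamma$ preserves every ideal generated by monomials. Put
$$I_\sigma=(u_{\sigma,1}-1,\ldots,u_{\sigma,d}-1)A.$$
Modulo $I_\sigma$, the map $\sigma$ is the identity on $\kb[P]$, and hence on $A$. Therefore $I_\sigma$ is generated by the elements $\sigma(f)/f-1$, where $f$ runs over all monomials. It follows that
\begin{equation}\label{E:1}
I_{\sigma\tau}\subseteq I_\sigma+I_\tau,\qquad I_{\sigma^{-1}}=I_\sigma,\qquad I_{\tau\sigma\tau^{-1}}=\tau(I_\sigma).
\end{equation}
Let $n\ge2$. We say that $\sigma$ is {\it $n$-dominated by $x_i$} if $\lambda_\sigma:=u_{\sigma,i}-1$ is a monomial in $\n$ and
$$u_{\sigma,j}-1\in\lambda_\sigma^nA\quad\text{for all }j\ne i.$$
In this case $I_\sigma=\lambda_\sigma A$. We say that $\sigma$ is {\it $n$-dominated} if this holds for some $i$, which may depend on $\sigma$.

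\begin{lemma}\label{L:wild}
Suppose that $\Gamma$ is a $p$-group and that every $\sigma\neq1$ is $2|\Gamma|^2$-dominated. Then $A^\Gamma$ has toric coordinates $y_j\in x_j^{p^{a_j}}(1+\n)$, for some integers $a_j\ge0$.
\end{lemma}

\begin{proof}
We use induction on $|\Gamma|$. Assume that $\Gamma\neq1$, and put $n=2|\Gamma|^2$ and $n'=n/p^2$. Then $n'\geq 2$ and
\begin{equation}\label{E:2}
n-p+1>pn'.
\end{equation}
By (\ref{E:1}) and Lemma \ref{L:toric}(iii), the ideals $I_\sigma$ with $\sigma\ne1$ are totally ordered by inclusion. Let $I$ be the smallest one. The set $\{\sigma\mid I_\sigma\subseteq I\}$ is a nontrivial normal subgroup, so it contains a central element $\rho$ of order $p$. Let $x_i$ dominate $\rho$, and put $\lambda=\lambda_\rho$. Thus $\lambda_\sigma$ divides $\lambda$ for all $\sigma\ne1$. In this proof $\tau$ always denotes an element of $\langle\rho\rangle$.

\medskip\noindent{\it Step 1: invariant functions.}
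We have $u_{\tau,j}-1\in\lambda^nA$ for $j\neq i$. For $\tau\neq1$ we also have $I_\tau=\lambda A$, so $u_{\tau,i}-1$ generates $\lambda A$. Consider
$$e=\frac{x_i^{p-1}}{\prod_{\tau\ne1}(x_i-\tau x_i)}\in\lambda^{1-p}A^\times.$$
By Lagrange interpolation, $\sum_\tau\tau(e)=1$. Define $\rho$-invariant elements
$$y_i=\prod_\tau\tau(x_i),\qquad y_j=\sum_\tau\tau(ex_j)\quad(j\ne i).$$
For $j\neq i$ we have $y_j/x_j-1=\sum_\tau\tau(e)(u_{\tau,j}-1)$. Hence
\begin{equation}\label{E:3}
y_i\in x_i^p(1+\lambda A),\qquad y_j\in x_j(1+\lambda^{n-p+1}A)\quad(j\ne i).
\end{equation}

\medskip\noindent{\it Step 2: the $y_j$ are toric coordinates of $A^\rho$.}
Put $P_0=\{m\in P\mid p\text{ divides }m_i\}$. Let $B$ be the completion of $\kb[P_0]$ at the image of the closed point of $\Spec A$. The extension $\kb[P_0]\subseteq\kb[P]$ is finite and purely inseparable, so $\widehat A=B\otimes_{\kb[P_0]}\kb[P]$. Thus $\widehat A$ is the direct sum of the eigenspaces of the derivation $\partial=x_i\,\partial/\partial x_i$, and $B=\ker\partial$. By (\ref{E:3}), the rule
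$$x^m\longmapsto y_i^{m_i/p}\prod_{j\ne i}y_j^{m_j}\in x^m(1+\lambda A)$$
defines a local homomorphism $\varphi:B\to\widehat A^\rho$. Both rings are domains of dimension $d$, so it is enough to prove that $\varphi$ is surjective.

Choose an additive map $\deg:P\to\N$ which vanishes exactly on the units of $P$. Let $\mathfrak a_s\subseteq\widehat A$ be the ideal generated by the $x^m$ with $m\in P$ and $\deg m\geq s$. It is the sum of its eigenspaces, and $\mathfrak a_s\cap B$ is generated by those $x^m$ which in addition have $m\in P_0$. The map $\varphi$ agrees with the inclusion modulo $\lambda$. Together with the formula for $\varphi(x^m)$, this gives
\begin{equation}\label{E:4}
\varphi(b)-b\in\lambda\mathfrak a_s\subseteq\mathfrak a_{s+1}\quad\text{for }b\in\mathfrak a_s\cap B.
\end{equation}
Next, $\rho(x^m)\in x^m(1+m_i\lambda+\lambda^2A)$. So the two continuous ring homomorphisms $\rho$ and $\mathrm{id}+\lambda\partial$ from $\widehat A$ to $\widehat A/\lambda^2\widehat A$ coincide. Applying these two facts to products $x^mc$ with $c\in\widehat A$, we get
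$$\rho(a)-a-\lambda\,\partial a\in\lambda^2\mathfrak a_s\quad\text{for }a\in\mathfrak a_s.$$
Now let $a\in\mathfrak a_s$ be $\rho$-invariant. Then $\partial a\in\lambda\mathfrak a_s\subseteq\mathfrak a_{s+1}$. Hence $a$ is congruent modulo $\mathfrak a_{s+1}$ to its component $b\in\mathfrak a_s\cap B$ of eigenvalue zero. By (\ref{E:4}), $a-\varphi(b)$ is an invariant element of $\mathfrak a_{s+1}$. Iterating and using completeness, we find that $\varphi$ is surjective.

\medskip\noindent{\it Step 3: every nontrivial element of $\Gamma/\langle\rho\rangle$ is $n'$-dominated on $A^\rho$.}
Let $\sigma\notin\langle\rho\rangle$. Put $u'_j=\sigma(y_j)/y_j$, which is a unit of $A^\rho$, and let $I'\subseteq A^\rho$ be the ideal generated by all $u'_j-1$. By (\ref{E:3}), and since $\rho$ is central,
\begin{equation}\label{E:5}
u'_i=\prod_\tau\tau(u_{\sigma,i}),\qquad u'_j\equiv u_{\sigma,j}\pmod{\lambda_\sigma^{n-p+1}A}\quad(j\ne i).
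\end{equation}
Divisibility between elements of $A^\rho$ can be tested in $A$. Moreover, an element of $A^\rho$ which divides a monomial of $A$ is a monomial of $A^\rho$, by Lemma \ref{L:toric}(i).

Suppose first that $\sigma$ is dominated by $x_l$ with $l\neq i$. By (\ref{E:5}), $u'_l-1$ is associated to $\lambda_\sigma$, and all other $u'_j-1$ lie in $\lambda_\sigma^{n-p+1}A$. So $\sigma$ is $n'$-dominated by $y_l$.

Suppose now that $\sigma$ is dominated by $x_i$. Then $u'_j-1\in\lambda_\sigma^{n-p+1}A$ for $j\ne i$. We bound $u_i'-1$ by Tate's argument from \cite[IV, \S1, Proposition 3]{Se}. By (\ref{E:1}) and the minimality of $I$, we have $I_{\sigma\tau}=I_\sigma$ for every $\tau$. Also $u_{\sigma\tau,j}-1\in\lambda_\sigma^nA$ for $j\neq i$. Hence $u_{\sigma\tau,i}-1$ is associated to $\lambda_\sigma$. Write
$$f(T)=\prod_\tau(T-\tau x_i)=\sum_{l=0}^pc_lT^{p-l}.$$
The coefficient $c_l$ lies in $x_i^lA\cap\Frac(A^\rho)$. This is the fractional ideal of a Weil divisor supported on the boundary of $\Spec A^\rho$, so it is generated by monomials of $A^\rho$. Therefore $\sigma(c_l)-c_l\in I'x_i^lA$. Since $f(x_i)=0$, we obtain
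$$x_i^p\prod_\tau(1-u_{\sigma\tau,i})=\sum_{l=0}^p\big(\sigma(c_l)-c_l\big)x_i^{p-l}\in I'x_i^pA.$$
Thus $\lambda_\sigma^p\in I'A\subseteq(u'_i-1)A+\lambda_\sigma^{n-p+1}A$. As $n-p+1>p$, the element $u'_i-1$ divides $\lambda_\sigma^p$. It is not a unit by (\ref{E:5}). Now (\ref{E:2}) shows that $\sigma$ is $n'$-dominated by $y_i$.

The lemma follows from the induction hypothesis applied to $\Gamma/\langle\rho\rangle$ acting on $A^\rho$.
\end{proof}

\begin{lemma}\label{L:quot}
Suppose that every $u_{\sigma,j}$ is congruent to a constant modulo $\n$, and that every $\sigma\neq1$ of $p$-power order is $2|\Gamma|^2$-dominated. Then $A^\Gamma$ has toric coordinates whose boundary is the image of the boundary of $\Spec A$.
\end{lemma}

\begin{proof}
The constants define a homomorphism $\Gamma\to(\kb^\times)^d$. Let $\Gamma_1$ be its kernel, so that $\Gamma/\Gamma_1$ is abelian of order prime to $p$. Suppose that $\sigma\in\Gamma_1$ has order prime to $p$. Averaging the $x_j$ over $\langle\sigma\rangle$ gives $\sigma$-invariant toric coordinates, by Lemma \ref{L:toric}(iv). So $\sigma=1$, and $\Gamma_1$ is a $p$-group.

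Let $y_j$ be the coordinates of $B=A^{\Gamma_1}$ given by Lemma \ref{L:wild}. The radical of $\n_BA$ is $\n$, so $\n\cap B=\n_B$. Hence $\sigma(y_j)/y_j\equiv\chi_j(\sigma)$ modulo $\n_B$, for characters $\chi_j$ of $\Gamma/\Gamma_1$. Let $z_j$ be the average of $\chi_j(\sigma)^{-1}\sigma(y_j)$ over $\Gamma/\Gamma_1$. Then $z_j\in y_j(1+\n_B)$ and $\sigma(z_j)=\chi_j(\sigma)z_j$. So the $z_j$ are toric coordinates of $B$ in which $\Gamma/\Gamma_1$ acts through the torus. A basis of the lattice of invariant elements $z^m$ gives toric coordinates of $A^\Gamma$.
\end{proof}

We turn to the geometric construction. Let $t_1,\ldots,t_d$ be independent variables and put $F_i=k(t_1,\ldots,t_i)$. All field extensions are taken in a fixed algebraic closure of $F_d$. A {\it good tower} is a sequence of projective varieties
$$Y_d\to Y_{d-1}\to\cdots\to Y_0,$$
with function fields $L_d\supseteq\cdots\supseteq L_0$ and dense open sets $U_i\subseteq Y_i$, such that the following conditions hold.
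\begin{enumerate}[(a)]
\item $L_i$ is a finite normal extension of $F_i$, and $G_i=\Aut(L_i/F_i)$ acts on $Y_i$.
\item $U_0=Y_0$. For $i\geq1$, the morphism $Y_i\to Y_{i-1}$ is a stable pointed curve which is smooth over $U_{i-1}$, and $G_i$ permutes its marked sections. The set $U_i$ is the preimage of $U_{i-1}$ with these sections removed.
\item Let $\sigma\in G_i$ fix a point $e$ of $Y_i$. If $e$ is a node of its fiber, then $\sigma$ does not exchange the two branches. If $e$ is a smooth unmarked point of its fiber, then $\sigma$ is the identity on the component of the fiber through $e$.
\end{enumerate}
We write $G=G_d$. This group acts on every $Y_i$.

\begin{lemma}\label{L:local}
In a good tower, let $x$ be a point of $Y_d$, and let $A_i$ be the local ring of its image in $Y_i$. There are elements $x_i\in A_i$ with the following properties, for every $i$.
\begin{enumerate}[\rm (i)]
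\item $x_1,\ldots,x_i$ are toric coordinates of $A_i$ with boundary $Y_i\setminus U_i$.
\item For $\sigma\in G_x$, the element $u_{\sigma,i}$ is a unit of $A_i$ which is congruent to a constant modulo $\n_{A_i}$.
\item If $\sigma\in G_x$ has $p$-power order, then
$$J_{\sigma,i}:=\Rad\big((u_{\sigma,1}-1,\ldots,u_{\sigma,i}-1)A_i\big)$$
is a proper ideal of $A_i$ generated by monomials.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct $x_i$ by induction. Let $P_{i-1}$ be the monoid of $A_{i-1}$. At a smooth unmarked point, take $x_i=1+z$, where $z$ restricts to a local parameter of the fiber. The new monoid is $P_{i-1}\times\Z$. At a marked point, take for $x_i$ an equation of the section. The new monoid is $P_{i-1}\times\N$. At a node, $A_i$ is a Henselization of $A_{i-1}[u,v]/(uv-\delta)$, where $\delta$ is a nonunit which is invertible on $U_{i-1}$. By Lemma \ref{L:toric}(i), after rescaling $v$ we may assume that $\delta=x^a$ with $a\in P_{i-1}$. Take $x_i=u$. The new monoid is generated by $P_{i-1}$, $(0,1)$ and $(a,-1)$. This proves (i).

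In each case $\sigma(x_i)$ is associated to $x_i$. At a node this holds because the pair $u,v$ is unique up to units and order, and $\sigma$ preserves the branches.

We claim that if $\sigma$ fixes a point of $Y_i$, then it is the identity on the stratum near that point. By induction, $\sigma$ is the identity on the stratum $S=\Spec(A_{i-1}/\n_{A_{i-1}})$. At a node or a marked point, the stratum maps isomorphically to $S$, and the claim follows. Consider a smooth unmarked point, lying on a component $E$ of the fiber. All nodes of the fiber persist over $S$. Normalizing along them gives a smooth stable pointed curve over $S$ whose closed fiber is the normalization of $E$. By (c), $\sigma$ is the identity on this closed fiber. By Lemma \ref{L:stable}(ii) it is the identity on the whole curve. This proves the claim.

Consequently the fixed locus of $\sigma$ meets every stratum in an open and closed subset. So in $\Spec A_i$ it is a union of closures of strata. Let $\mathfrak q$ be a prime in this locus, so that $\sigma$ is the identity modulo $\mathfrak q$. If $r$ is the order of $\sigma$, then for $j\le i$
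$$1=\prod_{l=0}^{r-1}\sigma^l(u_{\sigma,j})\equiv u_{\sigma,j}^r\pmod{\mathfrak q}.$$
Taking $\mathfrak q=\n_{A_i}$ gives (ii). If $r$ is a power of $p$, we get $J_{\sigma,i}\subseteq\mathfrak q$. Conversely, $\sigma$ is the identity modulo $J_{\sigma,i}$. So $J_{\sigma,i}$ is the radical ideal of the fixed locus, and (iii) follows from Lemma \ref{L:toric}(ii).
\end{proof}

Conditions (a) and (b) come from de Jong's construction. To obtain (c) one has to mark the unwanted fixed points. This creates new components and enlarges the group, so it may create new fixed points. We stop the process by marking the roots of all Hasse derivatives of a polynomial, much as derivatives are used in Thom's lemma in real algebraic geometry. Recall that the Hasse derivatives $f^{[j]}$ are defined by $f(t+h)=\sum_jf^{[j]}(t)h^j$, and that $(f^{[i]})^{[j]}=\binom{i+j}{i}f^{[i+j]}$.

\begin{lemma}\label{L:tower}
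Let $L$ be a finite extension of $F_d$ and $\Phi\subseteq L^\times$ a finite set. There is a good tower with $L\subseteq L_d$ such that all elements of $\Phi$ are invertible on $U_d$.
\end{lemma}

\begin{proof}
We use induction on $d$. For $d=0$ take a Galois closure of $L$. Let $d\geq1$. For a power $q$ of $p$, a good tower for the variables $t_i^{1/q}$ is also a good tower for the $t_i$. So, after changing the variables in this way and enlarging $L$, we may assume that $L/F_d$ is Galois.

Put $F=F_{d-1}$ and $t=t_d$. Let $C$ be the smooth projective curve over $\Fb$ with function field $L\Fb$. The morphism $t:C\to\mathbb P^1$ is Galois; let $N$ be its group. Choose a finite $\Aut(\Fb/F)$-stable set $S_1\subseteq\mathbb P^1(\Fb)$ which contains $0,1,\infty$, the branch points, and the images of the zeros and poles of the elements of $\Phi$.

\medskip\noindent{\it Step 1: the marked points.}
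Call a smooth point of a stable pointed curve over an algebraically closed field {\it special} if it is an isolated fixed point of an automorphism which permutes the marked points. There are finitely many special points. We claim that there is a finite set $T\subseteq C(\Fb)$ with the following property:
\begin{itemize}
\item[$(*)$] for every valuation ring $V\supseteq k$ of $\Fb$, every special point of the stable reduction of $(C,t^{-1}(S_1))$ over $V$ is the specialization of a point of $T$.
\end{itemize}
For a finite set $T$, let $\Omega_T$ be the set of those $V$ for which this holds. Each $V$ is Henselian, so smooth points lift, and the sets $\Omega_T$ cover the space of all $V$.

Given $T$, choose a projective model of a finite extension of $F$ over which $(C,t^{-1}(S_1))$ extends to a stable pointed curve and the points of $T$ extend to sections. The automorphisms permuting the marked points form a finite scheme over this model. By Chevalley's theorem, the special points of the fibers form a constructible set. Hence the locus in the model over which they all lie on the sections from $T$ is constructible. The set $\Omega_T$ consists of the $V$ whose center lies in this locus, so it is open in the constructible topology. The space of all $V$ is compact in this topology, and the claim follows.

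Choose a nonzero $f\in F[t]$ which vanishes at all finite points of $S_1\cup t(T)$. Let $S_2$ consist of $\infty$ and the roots of all nonzero polynomials $f^{[j]}$, $j\geq0$.

\medskip\noindent{\it Step 2: the tower.}
By Lemma \ref{L:stable}(i), $(C,t^{-1}(S_2))$ extends to a stable pointed curve over a projective model of a finite extension $F'$ of $F$. We take $F'$ so large that the total space has function field $LF'$ and the action of $N$ is defined over $F'$. Over a dense open subset of the model, the curve is smooth and the elements of $\Phi$ are invertible away from the marked sections. By the induction hypothesis and Lemmas \ref{L:dominate} and \ref{L:local}(i), there is a good tower ending in a variety $Y_{d-1}$ which maps to this model, with $U_{d-1}$ mapping into that open subset.

Let $Y_d\to Y_{d-1}$ be the pullback of the curve. Its function field $L_d=LL_{d-1}$ is normal over $F_d$. By Lemma \ref{L:stable}(ii), the group $G$ acts on $Y_d$. It also acts on the stable curve obtained by keeping only the marked points in $t^{-1}(S_1)$, which we call the {\it old} marked points. The kernel of the action of $G$ on $Y_{d-1}$ is $N$. It remains to verify (c) for $i=d$.

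If $d=1$, the fibers are smooth, their stabilizers are equal to $N$, and all ramification points are marked. So (c) holds. Let $d\geq2$. Fix a point $y$ of $Y_{d-1}$ and $\sigma\in G_y$. Let $C_2$ be the fiber of $Y_d$ over $y$, and let $C_2\to C_1$ be the contraction to the stable curve with the old marked points. Choose a discrete valuation ring dominating the local ring of $y$. Let $\K$ be the completed algebraic closure of its fraction field, and embed $\Fb$ in $\K$ over $L_{d-1}$. After extension of the residue field, $C_1$ and $C_2$ are the stable reductions of $C_{\K}$ for the two sets of marked points. We do not assume that $\sigma$ preserves the valuation.

\medskip\noindent{\it Step 3: $\sigma$ does not exchange the branches at a node of $C_1$ or $C_2$.}
Suppose first that $\tau\in N$ exchanges the branches at a node with equation $uv=\delta$. Then $\tau(u)=\varepsilon v$ for a unit $\varepsilon$. On the open annulus of points specializing to the node, $|\varepsilon v/u|$ is less than $1$ near one end and greater than $1$ near the other. So the Newton polygon shows that $\tau(u)-u$ has a zero there. Since $u$ is a coordinate on the annulus, this zero is a fixed point of $\tau$. This is impossible, because ramification points are marked.

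By Lemma \ref{L:stable}(iii), the quotient of the dual graph of $C_l$ by $N$, for $l=1,2$, is therefore the dual graph of a semistable reduction of $\mathbb P^1$. So it is a tree. The element $\sigma$ normalizes $N$ and preserves $t^{-1}(\infty)$. Hence it acts on this tree and fixes the vertex which carries $\infty$. An automorphism of a tree with a fixed vertex reverses no edge, as required.

\medskip\noindent{\it Step 4: the smooth fixed points.}
Suppose that $\sigma$ fixes a smooth unmarked point $e$ of $C_2$, and is not the identity on the component $E$ through $e$. If $E$ is not contracted in $C_1$, then the image of $e$ is a special point of $C_1$ whose only preimage is $e$. By $(*)$, $e$ is then marked, a contradiction.

So $E\cong\mathbb P^1$ belongs to a tree of rational curves which is contracted to a point of $C_1$. This tree has one or two distinguished points: the points where it meets the rest of $C_2$, and the old marked point on it, if there is one. By Step 3, $\sigma$ fixes each of them. Their projections to $E$ along the tree are fixed points of $\sigma$ different from $e$. As $\sigma$ has at most two fixed points on $E$, there is only one such projection, which we call $\infty_E$. Choose a coordinate $z$ on the affine line $E\setminus\{\infty_E\}$ with $z(e)=0$. Then $\sigma$ acts by $z\mapsto az$, where $a\ne1$ is a root of unity.

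Consider the points of $C_{\K}$ which specialize to this affine line or to the trees attached to it. They form a closed unit disc $\Delta$, with a coordinate lifting $z$. The disc contains no old marked point, so $t$ has no pole and no ramification on $\Delta$. Write $t=c+\pi w$ on $\Delta$, where $c,\pi\in\K$, $w(0)=0$, and $w$ has supremum norm $1$. The reduction $\overline w(z)$ is a nonconstant polynomial. We show that
\begin{equation}\label{E:6}
\overline w(az)=b\,\overline w(z)\quad\text{for some }b\neq1.
\end{equation}

The $N$-translates of $\Delta$ are equal or disjoint. So the stabilizer $N_E$ of $E$ acts freely on $\Delta$, and its orbits are the fibers of $w$. An automorphism of a closed disc of order prime to $p$ can be linearized by averaging, so it has a fixed point. Therefore $N_E$ is a $p$-group. The zeros of $w$ are simple and form one $N_E$-orbit. Hence the zeros of $\overline w$ form the $N_E$-orbit of $e$, and they all have the same multiplicity $m$, which is a power of $p$. Since $\sigma$ fixes $e$ and normalizes $N_E$, it preserves this orbit. Comparing the terms of lowest degree gives (\ref{E:6}) with $b=a^m$.

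By stability, $\Delta$ contains a marked point. Its image is a root of a nonzero polynomial $g=f^{[j]}$. Write $g(c+\pi w)=\gamma g_0(w)$, where $\gamma\in\K$ and $g_0$ has Gauss norm $1$. Then $\overline g_0$ is not constant. The zero divisor of $g(t)$ on $C$ is $G$-invariant and consists of marked points. So its specialization to $E\setminus\{\infty_E\}$, which is the divisor of $\overline g_0(\overline w(z))$, is $\sigma$-invariant and does not contain $e$. By (\ref{E:6}) it follows that $\overline g_0(bw)=\overline g_0(w)$.

Write $\overline g_0(w)=h(w^{p^s})$ with $h'\ne0$. Since $b^{p^s}\ne1$, the polynomial $h$ has no linear term. Therefore
$$\overline g_0^{\,[p^s]}(w)=h'(w^{p^s})$$
is nonzero and vanishes at $w=0$. It is the reduction of $\gamma^{-1}\pi^{p^s}g^{[p^s]}(c+\pi w)$. So $g^{[p^s]}$ is nonzero and has a root $c+\pi w_0$ with $|w_0|<1$. This root belongs to $S_2$. Since $\overline w(0)=0$, the function $w$ takes the value $w_0$ at a point with $|z|<1$. That point is marked and specializes to $e$, a contradiction. This proves (c).
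\end{proof}

Fix a good tower and put $Y=Y_d$. For a power $q$ of $p$, put $q_i=q^{d-i}$ and
$$L^{(q)}=L_1^{1/q_1}L_2^{1/q_2}\cdots L_d^{1/q_d}.$$
This is a finite purely inseparable extension of $L_d$ on which $G$ acts. For a toroidal modification $Y'$ of $Y$, let $Y'^{(q)}$ be the normalization of $Y'$ in $L^{(q)}$. We identify the points of $Y'$ and $Y'^{(q)}$.

In the notation of Lemma \ref{L:local}, the field $\Frac(A_i)$ is separable algebraic over both $L_i$ and $\kb(x_1,\ldots,x_i)$. So adjoining $L_i^{1/q_i}$ to it amounts to adjoining $x_1^{1/q_i},\ldots,x_i^{1/q_i}$. As $q_i$ divides $q_j$ for $j\le i$, we get
$$\Frac(A_d)\,L^{(q)}=\Frac(A_d)\big(x_1^{1/q_1},\ldots,x_d^{1/q_d}\big).$$
Normalization commutes with \'etale base change. Hence $Y'^{(q)}$ is toroidal, with toric coordinates $x_1^{1/q_1},\ldots,x_d^{1/q_d}$ at every point above $x$. It has the same cones as $Y'$. The next lemma is the central step of the proof.

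\begin{lemma}\label{L:twist}
Let $H$ be a subgroup of $G$ and $x$ a point of $Y$. There is a finite set $\Theta$ of monomials at $x$ with the following property. Let $Y'\to Y$ be an $H$-equivariant toroidal modification. Let $y$ be a point above $x$ such that, for each $\theta\in\Theta$, either $\theta$ or $\theta^{-1}$ is regular at $y$. Then, for some $q$, the variety $Y'^{(q)}/H$ is toroidal at the image of $y$.
\end{lemma}

\begin{proof}
Use the notation of Lemma \ref{L:local}. Let $P_i$ be the monoid of $A_i$, and put $n=2|G|^2$. Let $\mathcal V$ be the set of translation-invariant total preorders on $\Z^d$ for which all elements of $P_d$ are nonnegative. It is a closed subset of $\{0,1\}^{\Z^d}$, so it is compact. We regard $\nu\in\mathcal V$ as a homomorphism from the monomials modulo units to a totally ordered abelian group.

Fix $\nu\in\mathcal V$. Let $\sigma\ne1$ be an element of $G_x$ of $p$-power order, and write $u_j=u_{\sigma,j}$ and $J_j=J_{\sigma,j}$. Let $\nu(J_j)$ be the least value of a monomial in $J_j$, or $\infty$ if $J_j=0$. Since $\sigma\ne1$, we have $J_d\neq0$. Let $\Lambda$ be the smallest convex subgroup containing $\nu(J_d)$, and let $i$ be the first index with $\nu(J_i)\in\Lambda$.

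The elements of $P_i$ with value in $\Lambda$ form a face. Let $\p\subseteq A_i$ be its prime ideal, as in Lemma \ref{L:toric}(ii). By the choice of $i$ we have $J_{i-1}\subseteq\p$, while $J_i$ contains a monomial outside $\p$. So in $A_i/\p$ the element $u_i-1$ divides a power of that monomial. By Lemma \ref{L:toric}(i),(ii), there is a monomial $\lambda\in A_i$ with $\nu(\lambda)\in\Lambda$ such that
\begin{equation}\label{E:7}
u_i-1\in\lambda+\p,\qquad u_j-1\in\p\quad(j<i),\qquad u_j-1\in J_d\quad(j>i).
\end{equation}
The monomial $\lambda$ is not a unit, because $J_i$ is a proper ideal.

Choose finitely many monomial generators $\mu$ of $J_d$ and $\mu'$ of $\p$. For all large powers $q$ of $p$, the monomials
\begin{equation}\label{E:8}
\mu^q/\lambda^n\qquad\text{and}\qquad\mu'/\lambda^{nq^d}
\end{equation}
have nonnegative value. Indeed, $\nu(\lambda)$ is bounded by a multiple of $\nu(J_d)$, and $\nu(\mu')$ exceeds every element of $\Lambda$. Choose one $q=q(\nu)$ which works for all $\sigma$, and let $\Theta_\nu$ be the finite set of all the monomials (\ref{E:8}). The preorders which are nonnegative on $\Theta_\nu$ form a neighborhood of $\nu$. Finitely many of these neighborhoods cover $\mathcal V$. Let $\Theta$ be the union of the corresponding sets $\Theta_\nu$.

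Now let $y$ be as in the statement, with local ring $A'$. A vector in the relative interior of the cone of $y$ defines an element of $\mathcal V$. So it is nonnegative on one of the chosen sets $\Theta_\nu$. Every element of $\Theta$ is either nonnegative or nonpositive on the whole cone. Hence $\Theta_\nu\subseteq A'$. Put $q=q(\nu)$.

Let $\sigma\neq1$ be an element of $H_y$ of $p$-power order, with $i$ and $\lambda$ as above. The element $\lambda$ is not a unit of $A'$, since $y$ lies above $x$. By (\ref{E:7}) and (\ref{E:8}),
$$(u_i-1)A'=\lambda A',\qquad u_j-1\in\lambda^{nq^d}A'\quad(j<i),\qquad(u_j-1)^q\in\lambda^nA'\quad(j>i).$$
In the coordinates of $Y'^{(q)}$ we have
$$\sigma(x_j^{1/q_j})/x_j^{1/q_j}-1=(u_j-1)^{1/q_j}.$$
The local ring of $Y'^{(q)}$ at $y$ is normal, so divisibility in it can be tested after raising to a power. Since $q_j\le q^d$ for all $j$, and $qq_j\le q_i$ for $j>i$, the element $(u_i-1)^{n/q_i}$ divides $(u_j-1)^{1/q_j}$ for every $j\neq i$. Thus $\sigma$ is $n$-dominated by $x_i^{1/q_i}$.

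The other hypothesis of Lemma \ref{L:quot} follows from Lemma \ref{L:local}(ii), because the ideal $\n$ of this local ring is radical and contains $\n_{A_d}$. We conclude by applying Lemma \ref{L:quot} to $H_y$.
\end{proof}

We can now prove the main result, with a small supplement.

\begin{theorem}\label{T:1a}
Let $k$ be any field of characteristic $p>0$, let $X$ be a variety over $k$, and let $Z\subsetneq X$ be closed. There are a projective birational morphism $X'\to X$ with $X'$ normal, a finite open covering $X'=\bigcup_aV_a$, and finite, surjective, purely inseparable morphisms of varieties $\widetilde V_a\to V_a$ such that
\begin{enumerate}[\rm (i)]
\item $\widetilde V_a$ is smooth over a finite purely inseparable extension of $k$;
\item the reduced preimage of $Z$ in $\widetilde V_a$ is a simple normal crossings divisor.
\end{enumerate}
\end{theorem}

\begin{proof}
By Chow's lemma and passage to a projective closure, we may assume that $X$ is projective. After blowing up $Z$, we may assume that $Z$ is the support of an effective Cartier divisor.

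Suppose first that $k$ is perfect. Put $K=k(X)$ and choose a transcendence basis $t_1,\ldots,t_d$ of $K$. By Lemmas \ref{L:dominate} and \ref{L:tower}, there are a good tower with $K\subseteq L_d$ and a morphism $Y=Y_d\to X$ which sends the interior into $X\setminus Z$. Let $H=\Aut(L_d/K)$. Since $L_d/K$ is normal, $L_d^H$ is purely inseparable over $K$.

Let $Y'$ be an $H$-equivariant toroidal modification of $Y$. Call a point $y$ of $Y'$ {\it good} if, for some $q$, the variety $Y'^{(q)}/H$ is toroidal at the image of $y$. The good points form an open set. At a good point, let $A$ be the local ring of $Y'^{(q)}$ and put $B=A^{H_y}$. Monomials of $B$ are monomials of $A$. Conversely, the norm of a monomial of $A$ is a monomial of $B$, and it is associated to a power of the original one. So $A$ and $B$ have the same cone, with commensurable lattices. A subdivision of this cone gives toroidal modifications of $\Spec A$ and $\Spec B$. Both are normal and the first is finite over the second, so the second is the quotient of the first by $H_y$. Consequently:
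\begin{itemize}
\item[$(**)$] above a good point, an $H$-equivariant toroidal modification $Y''\to Y'$ induces a toroidal modification $Y''^{(q)}/H\to Y'^{(q)}/H$, given by the same subdivision. In particular, all points above a good point are good.
\end{itemize}

\noindent{\it Step 1: a model all of whose points are good.}
Let $Y^{\mathrm s}\to Y$ be as in Lemma \ref{L:subdiv}(i). Let $D_1,\ldots,D_r$ be the sums over the $H$-orbits of its boundary components. These are smooth $H$-stable divisors.

Fix a point $x$ of $Y$, and let $\Theta$ be as in Lemma \ref{L:twist}. At each point of $Y^{\mathrm s}$ above $x$, the divisor of each $\theta\in\Theta$ has the form $D^+-D^-$, where $D^+$ and $D^-$ are effective combinations of the $D_l$. Since the fiber is quasi-compact, finitely many pairs $(D^+,D^-)$ suffice. Let $\mathcal I_x$ be the product of the corresponding ideals $\mathcal O(-D^+)+\mathcal O(-D^-)$. Its normalized blow-up is an $H$-equivariant toroidal modification of $Y$. By Lemma \ref{L:twist}, all its points above $x$ are good. By properness, the same holds above a neighborhood of $x$.

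Finitely many of these neighborhoods cover $Y$. Let $Y'$ be the normalized blow-up of the product of the corresponding ideals $\mathcal I_x$. By $(**)$, every point of $Y'$ is good.

\medskip\noindent{\it Step 2: a regular subdivision.}
Let $y$ be a point of $Y'$, and let $B$ be as above. Let $M_y$ and $M_B$ be the groups of monomials modulo units of $Y'$ at $y$ and of $B$. Then $M_B[1/p]$ is a subgroup of finite index in $M_y[1/p]$, and it does not depend on $q$. Put
$$M'_y=M_y\cap M_B[1/p].$$
This lattice has index prime to $p$ in $M_y$, and $M'_y[1/p]=M_B[1/p]$.

On a toroidal variety the groups of monomials modulo units are locally constant along the strata, and the restriction maps to nearby strata are surjective. The groups $M'_y$ have the same two properties. Indeed, surjectivity can be checked after inverting $p$ and after localizing at $p$, where it reduces to the surjectivity for $M_B$ and for $M_y$ respectively. So the $M'_y$ form a second $H$-invariant integral structure on the complex of $Y'$.

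The divisors $D_l$ define an $H$-invariant map from this complex to $\mathbb R^r$ which is injective on each cone. Hence the quotient by $H$ is again a conical polyhedral complex with integral structure. Apply Lemma \ref{L:subdiv}(ii) to the quotient and pull back the subdivision. We obtain an $H$-equivariant toroidal modification $Y''\to Y'$ whose cones are regular for the lattices dual to the $M'_y$. Put $W=Y''/H$. This is a normal projective variety with function field $L_d^H$, and it maps to $X$.

\medskip\noindent{\it Step 3: the local covers.}
Let $w$ be a point of $W$. By $(**)$, there is a $q$ such that $Y''^{(q)}/H$ is toroidal on a Zariski neighborhood $V$ of $w$. The variety $V$ is finite and purely inseparable over an open subset of $W$. It is strict, because distinct rays of a cone of $Y''$ lie in distinct $H$-orbits.

Let $Q$ be the monoid of regular monomials modulo units of $V$ at $w$. By strictness, its elements are Cartier divisors on a Zariski neighborhood of $w$. Choose local equations for a basis of the group generated by $Q$. After shrinking $V$, they define a morphism $V\to\Spec k[Q]$. Together with parameters of the stratum of $w$, they generate the maximal ideal at $w$ through this morphism. A comparison of completions, as in Lemma \ref{L:toric}(iv), shows that the morphism is smooth at $w$. So we may assume that it is smooth.

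By Step 2, $Q[1/p]\cong\N[1/p]^s$ for some $s$. Thus $Q$ is contained in a monoid $Q'\cong\N^s$ with $p^eQ'\subseteq Q$ for some $e$. The scheme
$$\widetilde V=V\times_{\Spec k[Q]}\Spec k[Q']$$
is finite, surjective and purely inseparable over $V$, and it is smooth over $\Spec k[Q']=\mathbb A^s$. So it is a smooth variety whose boundary is a simple normal crossings divisor. The preimage of $Z$ is a divisor contained in this boundary, hence a union of its components. Finitely many of the sets $\widetilde V$ cover $W$.

\medskip\noindent{\it Step 4: return to the function field of $X$.}
Let $X'$ be the topological space of $W$ with the sheaf $\mathcal O_W\cap K$. If $\Spec R$ is an affine open subset of $W$, then $k[R^{p^e}]\subseteq R\cap K\subseteq R$ for large $e$. So $X'$ is a normal variety with function field $K$, and $W\to X'$ is finite, surjective and purely inseparable. A $p$-power of an ample line bundle on $W$ descends to $X'$, so $X'$ is projective. The morphism $W\to X$ factors through $X'$. This proves the theorem when $k$ is perfect.

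For arbitrary $k$, carry out Steps 1--3 for $(X\otimes_kk^{\mathrm{perf}})_{\mathrm{red}}$. The variety $W$, its morphism to $X$, and the finitely many covers $\widetilde V$ with their boundaries descend to a finite purely inseparable extension of $k$. Now apply Step 4, which does not use that $k$ is perfect.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:1}]
Write $R$ as a localization of the coordinate ring of an affine variety $X$. The morphism $X'\to X$ of Theorem \ref{T:1a} is projective and birational, so it is the blow-up of a nonzero ideal. Let $I$ be the extension of this ideal to $R$. Every Zariski local ring $B$ of $\Proj R[It]$ is a local ring of $X'$. So there is a regular local ring $S$, finite over $B$, with $B\subseteq S\subseteq B^{1/p^e}$ for some $e$. This proves (i). The $e$-th power of Frobenius on $H^i_{\m}(B)$ factors through $H^i_{\m}(S)$, which vanishes for $i<\dim B$. This proves (ii). Finally, every ideal of $S$ is tightly closed. So for an ideal $J$ of $B$ we have $J^*\subseteq JS\cap B\subseteq J^F\subseteq J^*$, which proves (iii).
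\end{proof}

\end{document}
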